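\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\Sm}{{\mathcal S}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\ZZ}{{\mathbf Z}}
\newcommand{\QQ}{{\mathbf Q}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgc}{sgc}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Noncommutative shifts of finite type]
{Shift equivalence classifies noncommutative shifts of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $A$ be the adjacency matrix of a finite directed graph without sinks or sources, and let $(\Sigma_A,\sigma_A)$ be the shift on its bi-infinite paths. For integers $a<b$, let $H_A[a,b]$ be the finite-dimensional $C^*$-algebra with matrix units $e_{\mu\nu}$, where $\mu,\nu$ are paths running from time $a$ to time $b$ with a common initial vertex and a common terminal vertex. Prolonging paths gives unital inclusions. The inductive limit $H_A$ is the homoclinic, or bilateral, algebra of $A$ (\cite{Kr}, \cite{Ru}). Translation by one step to the right is an automorphism $\alpha_A$ of $H_A$.

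The system $(H_A,\alpha_A)$ is the noncommutative two-sided shift of finite type. Its diagonal $C(\Sigma_A)$ carries the classical shift. The half-line algebra $H_A[0,\infty)$ sits in the Cuntz--Krieger algebra $\OO_A$ of \cite{CK} through $e_{\mu\nu}=S_\mu S_\nu^*$, and there $\alpha_A$ agrees with the canonical map $\phi_A(x)=\sum_eS_exS_e^*$. Thus $\alpha_A$ is the natural extension of this restriction of $\phi_A$. In this paper we classify these systems up to conjugacy.

Voiculescu's topological entropy (\cite{Vo}, \cite{Br}) gives a first invariant. Choda computed it for the canonical endomorphism of a Cuntz algebra \cite{Cho}, and Boca and Goldstein proved that $\hgt(\phi_A)=\log r(A)$, where $r(A)$ is the spectral radius \cite{BG}. The entropy of $\alpha_A$ has the same value.

Two matrices $A,B$ are \emph{shift equivalent} if
$$AR=RB,\qquad SA=BS,\qquad RS=A^\ell,\qquad SR=B^\ell$$
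for some $\ell\geq1$ and some nonnegative integer matrices $R,S$. Williams' conjecture \cite{Wi} asserted that this relation classifies the classical shifts. Kim and Roush disproved it for primitive matrices \cite{KR2}.

Holton proved that $\alpha_A$ has the Rohlin property when $A$ is primitive \cite{Ho}. Together with \cite{EK}, this shows that shift equivalence implies outer conjugacy, a relation too coarse to detect even the entropy. He left open whether $(H_A,\alpha_A)$ itself is a stronger invariant than shift equivalence \cite[Introduction]{Ho}. We show that it is exactly as strong, so that Williams' conjecture holds for the noncommutative systems.

\medskip
{\bf Theorem.} {\em Let $A$ and $B$ be irreducible nonnegative integer matrices which are not permutation matrices. There is a $*$-isomorphism $\Theta:H_A\to H_B$ with $\Theta\alpha_A=\alpha_B\Theta$ if and only if $A$ and $B$ are shift equivalent.}
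\medskip

The isomorphism can be chosen \emph{exponentially local}: there are $C>0$ and $\rho<1$ such that $\dist(\Theta(x),H_B[a-r,b+r])\leq C\rho^r\|x\|$ for all $a,b,r$ and $x\in H_A[a,b]$, and likewise for $\Theta^{-1}$.

In particular, the two nonconjugate shifts of Kim and Roush are the restrictions of one automorphism of a simple AF algebra to two invariant diagonals. Conjugacy of the noncommutative systems is also decidable, by \cite{KR1}. For comparison, Bratteli and Kishimoto classified the stabilized gauge actions of primitive matrices by shift equivalence \cite{BrK}. There inner perturbations of the shift are harmless, whereas here none is allowed. In the algebraic category, Bilich and Dor-On have shown that graded Leavitt path algebras remember the classical conjugacy class \cite{BD}.

Necessity comes from entropy and K-theory. For sufficiency we must remove the obstruction used by Kim and Roush, the sign-gyration numbers. We rotate a single periodic orbit by a Hamiltonian flow, passing through superpositions of paths. We then replace this orbit by a long one, and use the K-theory of Cuntz--Krieger algebras to carry the rotation over to the new system. This gives, at arbitrarily small entropy, a conjugacy with a sign-gyration number that no classical conjugacy can have. It can be implanted into any mixing shift of finite type. At the last step we use the main theorem of the recent preprint \cite{Dec}, quoted as (S3) below, which says that there are no further classical obstructions. None of the numbered lemmas and propositions depends on \cite{Dec}.

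\section{Proof of the theorem}

Until the final proof, the matrices $A,B$ are primitive with spectral radius greater than $1$. We refer to \cite{LM} for symbolic dynamics. For an unbounded interval $I$, the algebra $H_A(I)$ is the closure of the union of the $H_A[a,b]$ with $[a,b]\subset I$. The algebras of intervals which share at most an endpoint commute. We write $I^{+r}$ for the $r$-neighbourhood of $I$, and $O(r^{-\infty})$ for a quantity that decays faster than every power of $r$.

We start with necessity. The idea of multiplying K-classes by means of asymptotic commutativity is taken from Killough and Putnam \cite{KP}.

\begin{prop}\label{nec}
If $(H_A,\alpha_A)$ and $(H_B,\alpha_B)$ are conjugate, then $A$ and $B$ are shift equivalent.
\end{prop}

\begin{proof}
The first $m$ translates of $H_A[-a,a]$ lie in $H_A[-a,a+m]$, whose rank is the number of paths of length $2a+m$. Hence $\hgt(\alpha_A)\leq\log r(A)$. Restriction to $C(\Sigma_A)$ gives the reverse inequality (\cite{Vo}, \cite{Br}; compare \cite{BG}). Therefore $r(A)=r(B)$.

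Let $V$ be the vertex set, and let $\VV_A\subset\QQ^V$ be the eventual range of $A$ on columns. In this proof $A^m$, $m\in\ZZ$, means the power on $\VV_A$, extended by zero on the eventual kernel. A projection $e\in H_A[a,b]$ has a $V\times V$ matrix of ranks $Z$, and $[e]\mapsto A^aZA^{-b}$ identifies
$$K_0(H_A)=\bigcup_mA^{-m}M_V(\ZZ)A^{-m}\subset\End(\VV_A),\qquad (\alpha_A)_*=\Ad A .$$
Counting paths shows that $[e\,\alpha_A^m(f)]=[e]\cdot(\alpha_A)_*^m[f]$ for local projections $e,f$ and all large $m$.

Let $\Theta$ be a conjugacy. Approximating $\Theta(e)$ and $\Theta(f)$ by local projections, we get
$$\Theta_*\big([e]\cdot(\alpha_A)_*^m[f]\big)=\Theta_*[e]\cdot\Theta_*(\alpha_A)_*^m[f]$$
for all large $m$. The identity of $\End(\VV_A)$ is a rational combination of arbitrarily high powers of $(\alpha_A)_*$. So $\Theta_*$ extends to an algebra isomorphism $\End(\VV_A)\to\End(\VV_B)$, which is implemented by a linear isomorphism $T$. Since $TAT^{-1}$ and $B$ induce the same inner automorphism, they are proportional. Primitivity and $r(A)=r(B)$ force $TAT^{-1}=B$. We identify the two spaces by $T$, so that $K_0(H_A)=K_0(H_B)$.

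Put $G_A=\bigcup_mA^{-m}\ZZ^V$. For a prime $\ell$, decompose $\VV_A\otimes\QQ_\ell=\mathcal N\oplus\mathcal U$ according to whether the eigenvalues of $A$ are nonunits or units. By Fitting's decomposition of $\ZZ_\ell^V$, we have $G_A\otimes\ZZ_\ell=\mathcal N\oplus L_A$ for a lattice $L_A\subset\mathcal U$, and the compression of $K_0(H_A)\otimes\ZZ_\ell$ to $\mathcal U$ is $\End(L_A)$. Thus $\End(L_A)=\End(L_B)$, which gives $L_B=\ell^{n_\ell}L_A$ for an integer $n_\ell$. For almost all $\ell$ we have $n_\ell=0$. It follows that $G_B=\big(\prod_\ell\ell^{n_\ell}\big)G_A$. The pairs $(G_A,A)$ and $(G_B,B)$ are therefore isomorphic, and for primitive matrices this is shift equivalence \cite[Sections 7.3 and 7.5]{LM}.
\end{proof}

Our conjugacies will come from single unitary matrices. Regard a nonnegative integer matrix as a matrix of Hilbert spaces of the given dimensions, and multiply such matrices using $\oplus$ and $\otimes$. Let $\End(R)$ be the direct sum of the operator algebras of the entries of $R$, so that $H_A[a,b]=\End(A^{b-a})$. Identity tensor factors will be suppressed.

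A \emph{transducer} is an entrywise unitary $u:AR\to RB$, with $R\neq0$. By primitivity $R$ has no zero row or column. Moving $R$ to the left one step at a time gives unitaries $u_N:A^NR\to RB^N$. Put
$$\eta_N=\sup_{D,\,y}\dist\big(u_N^*yu_N,\End(DA^N)\big),\qquad
\eta'_N=\sup_{D,\,x}\dist\big(u_Nxu_N^*,\End(B^ND)\big),$$
where $D$ runs over all nonnegative integer matrices of compatible size, and $y\in\End(DR)$, $x\in\End(RD)$ are contractions. Both sequences are bounded by $1$. They are submultiplicative. Indeed, further steps commute with $\End(DA^N)$, while the error term lies in $\End(D'R)$ with $D'=DA^N$; the same argument applies to $\eta'$. Following the terminology of Kretschmann and Werner for memory channels \cite{KW}, we call $u$ \emph{forgetful} if $\eta_N,\eta_N'<1$ for some $N$. Both sequences then decay exponentially.

\begin{lem}\label{trans}
If $u:AR\to RB$ is forgetful, then $(H_A,\alpha_A)$ and $(H_B,\alpha_B)$ are conjugate by an exponentially local isomorphism, and $R$ induces an isomorphism of dimension triples.
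\end{lem}

\begin{proof}
Let $U_N$ be $u_{2N}$ placed on $[-N,N]$. For $y\in H_B[a,b]$ and large $N$, the operator $U_N^*yU_N$ is within $\eta_{N-b}\|y\|$ of some $y_N\in H_A[a,N]$. When $N$ increases, the new factors on the left commute with $y$ and those on the right commute with $y_N$. So $(y_N)$ converges to an element $\Psi(y)$. This defines a unital $*$-homomorphism $\Psi:H_B\to H_A$ which intertwines the shifts and satisfies the exponential estimate. In the same way $U_NxU_N^*$ defines $\Theta:H_A\to H_B$. For local $x$ and $y$,
$$\|\Psi(y)-x\|=\lim_N\|U_N^*yU_N-x\|=\|y-\Theta(x)\|,$$
so $\Psi=\Theta^{-1}$.

Now let $D$ be a row of ones. The embeddings $\Ad u_N:\End(DA^N)\to\End(DRB^N)$ are compatible. Their limit has dense range because $\eta_N\to0$. It is thus an isomorphism of the AF algebras whose ordered $K_0$-groups are the dimension groups of $A$ and $B$, and it induces right multiplication by $R$.
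\end{proof}

We next recall the facts about Hamiltonian evolutions that we need. Write $H=H_A$ and $\alpha=\alpha_A$. An \emph{interaction} is a sequence of self-adjoint elements $g_r(\tau)\in H[0,r]$, piecewise continuous in $\tau\in[0,1]$, with $\sup_\tau\|g_r(\tau)\|=O(r^{-\infty})$. It defines derivations and automorphisms by
\begin{equation}\label{flow}
\delta_\tau(x)=i\sum_r\sum_{m\in\ZZ}[\alpha^m(g_r(\tau)),x],\qquad
\beta^\tau(x)=x+\int_0^\tau\beta^s(\delta_s(x))\,ds
\end{equation}
for local $x$. We call $\beta=\beta^1$ \emph{locally generated}. Such automorphisms commute with $\alpha$ and form a group.

For an interval $J$, let $\beta_J$ be obtained by keeping only the terms with $[m,m+r]\subset J$. It preserves $H(J)$ and fixes the algebras on either side of $J$ pointwise. The Lieb--Robinson bounds give, uniformly in the intervals,
\begin{equation}\label{LR}
\|\beta_J^{\pm1}(x)-\beta_{J'}^{\pm1}(x)\|=O(r^{-\infty})\|x\|
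\qquad\text{if }x\in H(I),\quad J\cap I^{+r}=J'\cap I^{+r}.
\end{equation}
See \cite[Section 3]{NSY}; the proofs use only that the algebras of non-overlapping intervals commute. In particular $\beta_J^{\pm1}(x)$ is within $O(r^{-\infty})\|x\|$ of $H(I^{+r})$. We extend automorphisms normally to $H^{**}$, and then \eqref{LR} holds on the weak closure of $H(I)$. Finally, solving $\dot w=iw\,\beta^\tau_{[1,\infty)}(\sum_rg_r(\tau))$ with $w(0)=1$ gives a unitary $w$ such that
\begin{equation}\label{stair}
\beta_{[0,\infty)}=\Ad w\circ\beta_{[1,\infty)},\qquad\dist(w,H[0,r])=O(r^{-\infty}).
\end{equation}

The main construction takes place on two explicit graphs. Fix $n,k\geq2$ and a positive multiple $M$ of $nk$, and put
$$\Phi(t)=1+t^n+\dots+t^{n(k-1)},\qquad f(t)=t^M\big(\Phi(t)-t^n\big)+(t^{M-1}+t^{M+1})\Phi(t).$$
The graph $X$ is a bouquet of simple loops at a vertex $o$. One loop $p$, the \emph{cycle}, has length $n$. The others are the \emph{defects}, and $f$ is the generating polynomial of their lengths. We use the same letter for a graph and its matrix. The polynomial $\det(1-tX)=1-t^n-f(t)$ equals $1$ at the roots of $\Phi$. At the $n$th roots of unity it is an algebraic integer congruent to $1$ modulo $k$. Hence
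\begin{equation}\label{unit}
\det\Phi(X)=\pm1,\qquad\det(1-X^n)\neq0 .
\end{equation}

The graph $Y$ is obtained by lengthening the cycle, as in Boyle's covering lemma \cite{Bo}. Replace $p$ by a cycle with vertex set $\ZZ/nk$. Each defect ends at $0$, and its first edge is replaced by $k$ copies, starting at $0,n,\dots,(k-1)n$. Both $X$ and $Y$ are primitive. The natural map $\pi:Y\to X$ is bijective on the edges leaving any given vertex. A path in $Y$ is therefore the same thing as an initial vertex $i$ together with a path in $X$ starting at $\pi(i)$.

Let $\mathcal Z$ be the kernel of the map induced by $\pi$ on integer row vectors. It is spanned by the differences $\mathbf e_i-\mathbf e_{i'}$ of basis vectors with $i,i'\in\ZZ/nk$ and $i\equiv i'\pmod n$. On $\mathcal Z$ the matrix $Y$ acts by the rotation $K:i\mapsto i+1$, and $\Phi(K)=0$. By \eqref{unit}, the range of $\Phi(Y)$ is a complement of $\mathcal Z$ over $\ZZ$. So
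\begin{equation}\label{split}
Y=U(X\oplus K)U^{-1}
\end{equation}
with $U$ invertible over $\ZZ$, and every matrix commuting with $Y$ preserves both summands.

From now until the end of Proposition \ref{model}, $H=H_X$ and $\alpha=\alpha_X$. For $j\in\ZZ/n$, consider the point of $\Sigma_X$ which follows $p$ and is at $o$ at the times congruent to $j$. Let $\Omega_j$ be the corresponding pure state of $H$. Let $E_I^j\in H^{**}$ be the diagonal projection of the paths which agree with this point on $I$, and put $E_I=\sum_jE_I^j$.

The next lemma is a form of quasi-adiabatic continuation \cite{HW}, with an explicit generator.

\begin{lem}\label{move}
There is a locally generated $\beta$ with $\Omega_{j+1}\circ\beta=\Omega_j$ for all $j$.
\end{lem}

\begin{proof}
Choose distinct defects $q_0,q_1,q_2$ of lengths $M+1$, $M-1$, $M-1+n$. For $\theta\in[0,\pi/2]$, concatenate independent blocks $p,\ q_0q_1,\ q_0q_2$ with probabilities $\cos^2\theta,\ \frac12\sin^2\theta,\ \frac12\sin^2\theta$. Let $\mathbf P_\theta$ be the $\sigma^n$-invariant law in which the blocks begin at times in $n\ZZ$. This is a time-periodic Markov chain on $X$, so
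$$\omega_\theta(e_{\mu\nu})=\big(\mathbf P_\theta[\mu]\,\mathbf P_\theta[\nu]\big)^{1/2}$$
defines a weak$^*$ continuous path of states, with $\omega_0=\Omega_0$. The blocks $p,\ q_1q_0,\ q_2q_0$, beginning at times in $1+n\ZZ$, give a second such path. It runs from $\Omega_1$ to the same state $\omega_{\pi/2}$. It suffices to implement each path by an interaction. We treat the first; the second is identical after a translation.

For every $\theta$, the lengths of the blocks of positive probability have greatest common divisor $n$. By compactness, the renewal probabilities converge exponentially to a limit bounded away from $0$, uniformly in $\theta$. Consider the vertices at times $-r$ and $r$ and the edge starting at time $0$. Conditioning on the blocks that cover these times shows that their joint law has density $1+O(\rho^r)$ with respect to the product of the marginals. Here $\rho<1$, and the bound is uniform in $\theta\in(0,\pi/2)$.

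Let $\xi\in H[0,1]$ be the diagonal element equal to $-\tan\theta$ on the first edge of $p$, to $\cot\theta$ on the first edge of each other block, and to $0$ elsewhere. Its conditional mean given the past is $0$, and its variance is at most $1$. Differentiating the products of transition probabilities gives, for local $x$,
\begin{equation}\label{score}
\dot\omega_\theta(x)=\sum_{m\in n\ZZ}\omega_\theta\big(\alpha^m(\xi)x+x\alpha^m(\xi)\big).
\end{equation}
To justify this, start the chain with a block at time $-nl$ and let $l\to\infty$. The terms far to the right vanish, and those far to the left are exponentially small.

Let $P_r$ be the support projection of $\omega_\theta$ in $H[-r,r]$. These projections decrease, and they depend continuously on $\theta\in(0,\pi/2)$. In each summand, $P_r$ projects onto the span of $\sum_\mu\mathbf P_\theta[\mu]^{1/2}\mu$. The density estimate thus gives $\|\xi P_r\|\leq2$ and $\|P_r\xi P_r\|=O(\rho^r)$ for $r\geq r_0$, uniformly in $\theta$. The terms of
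$$Z=(1-P_{r_0})\xi P_{r_0}+\sum_{r\geq r_0}(P_r-P_{r+1})\xi P_{r+1}$$
are therefore uniformly $O(\rho^r)$. If $\psi$ is the GNS vector of $\omega_\theta$, then $Z\psi=\xi\psi$ and $Z^*\psi=0$. Each edge occurs under $\mathbf P_\theta$ in at most one residue class of times, so $\alpha^m(Z)$ and $\alpha^m(Z^*)$ annihilate $\psi$ for $m\notin n\ZZ$.

Hence \eqref{score} reads $\dot\omega_\theta=\omega_\theta\circ\delta_\theta$ for the interaction given by the terms of $i(Z-Z^*)$. Let $\beta^\theta$ be its flow. For local $x$ and bounded $J$, the derivative of $\omega_\theta((\beta_J^\theta)^{-1}(x))$ involves only terms crossing the boundary of $J$. By \eqref{LR} it tends to zero uniformly as $J$ increases. So $\omega_{\pi/2}=\omega_0\circ\beta^{\pi/2}$.
\end{proof}

Let $\beta$ be any automorphism as in Lemma \ref{move}, and put $\vartheta=\alpha^{-1}\beta$. Then $\vartheta$ fixes each $\Omega_j$, and uniformly over all intervals $I$,
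\begin{equation}\label{runs}
\big\|(1-\vartheta^{\pm1}(E_I^j))E^j_{I^{+r}}\big\|=\big\|(1-E^j_I)\vartheta^{\mp1}(E^j_{I^{+r}})\big\|=O(r^{-\infty}).
\end{equation}
Indeed, $1-E^j_I$ is at most the sum of the projections $1-E^j_{[m,m+1]}$ with $[m,m+1]\subset I$. The image of such a projection has expectation zero in $\Omega_j$. It is within $O(s^{-\infty})$ of $H[m-s,m+s]$, in which $E^j_{[m-s,m+s]}$ is minimal. So its compression by $E^j_{I^{+r}}$ is $O(s^{-\infty})$, where $s$ is the distance from $m$ to the boundary of $I^{+r}$. Summing over $m$ proves \eqref{runs}.

To pass from $X$ to $Y$, we must arrange that $\vartheta$ preserves the time since the last defect, modulo $nk$. For $a\in n\ZZ$ put $e_a=E^0_{[a,\infty)}$ and $d_a=e_a-e_{a-n}$. Thus $d_a$ says that the last defect ends at time $a$. For $a<b$ in $n\ZZ$ put
$$\KK[a,b]=(e_b-e_a)H[a,b](e_b-e_a).$$
An operator $y\in H^{**}$ has \emph{width at most} $r\in n\ZZ$ if it is the strong sum of its entries $y_{ab}=d_ayd_b$, and $y_{ab}\in\KK[c-r,c]$ for $c=\max(a,b)$. Widths add under multiplication.

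Let $\TT$ be the norm closure of the $\alpha^{nk}$-invariant operators of finite width. Its unit is $1_\TT=\sum_ad_a$. Let $\gamma=\alpha^n|_\TT$, and let $\TT_1$ be the fixed point algebra of $\gamma$. The norm
$$|y|=\sum_l\sup_a\|y_{a+l,a}\|$$
is submultiplicative, and $\|y\|\leq|y|\leq2r\|y\|$ if $y$ has width at most $r$.

A \emph{rapid series} is a sum $\sum_ry^{(r)}$ with $y^{(r)}\in\TT$ of width at most $r$ and norm $O(r^{-\infty})$. The sums of rapid series form a dense $*$-subalgebra $\Sm\subset\TT$. It consists of the elements whose distance to the operators of width at most $r$ is $O(r^{-\infty})$. If $y\in\Sm$ and a power series has radius of convergence greater than $\|y\|$, then its value at $y$ is in $\Sm$. To see this, truncate both the width and the series at $r$, which gives an approximation of width $r^2$ with error $O(r^{-\infty})$.

A \emph{counter} is a projection $c\in\Sm$ with $\sum_{j=0}^{k-1}\gamma^j(c)=1_\TT$. The basic example is
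$$C_0=\sum_{a\in nk\ZZ}d_a .$$

\begin{lem}\label{homotopy}
Any two counters are conjugate by a finite product of unitaries $e^{ih}$ with $h=h^*\in\Sm\cap\TT_1$.
\end{lem}

\begin{proof}
Let $\KK$ be the closure of $\bigcup_aH(-\infty,a]e_a$. This is an AF algebra with $K_0(\KK)=\varinjlim(\ZZ^V,X)$, where $V$ is the vertex set of $X$. On this group $\alpha^n$ acts as $X^n$. For $q=n$ and $q=nk$, the crossed product $\KK\rtimes_{\alpha^q}\ZZ$ is stably isomorphic to the Cuntz--Krieger algebra of the transpose of $X^q$. It is therefore simple and purely infinite (\cite{CK}, \cite{Cu}).

Let $\mathsf v$ be the implementing unitary, and put $d=\sum_{0\leq a<q}d_a$. The formula
$$\mathsf v^{-l}x\longmapsto\sum_{j\in\ZZ}\alpha^{qj}(x),\qquad x\in\alpha^{ql}(d)\KK d,$$
defines a $*$-homomorphism which is isometric on each spectral subspace. It extends to the corner $d(\KK\rtimes_{\alpha^q}\ZZ)d$, and is injective by simplicity. Its range is $\TT_1$ for $q=n$ and $\TT$ for $q=nk$.

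The Pimsner--Voiculescu sequence and \eqref{unit} now give $K_1(\TT_1)=0$ and $K_0(\TT)=K_0(\KK)/(1-X^{nk})K_0(\KK)$. On the latter group $\sum_{j<k}\gamma_*^j$ is induced by $\Phi(X)$, and so is bijective. Any two counters $c,c'$ thus have the same $K_0$-class. By \cite{Cu} there is $v\in\TT$ with $v^*v=c$ and $vv^*=c'$. Then $z=\sum_{j<k}\gamma^j(v)$ is a unitary in $\TT_1$ with $zcz^*=c'$. Again by \cite{Cu}, the unitary group of $\TT_1$ is connected.

Write $z$ as a product of exponentials, and approximate the exponents by self-adjoint elements of finite width. This reduces the problem to the case where $\|c-c'\|$ is small. Then $\sum_{j<k}\gamma^j(c'c)\in\Sm\cap\TT_1$ is close to $1_\TT$ and intertwines $c$ and $c'$. Its unitary part is $e^{ih}$ with $h\in\Sm\cap\TT_1$.
\end{proof}

The unitaries $e^{ih}$ act only near the last defect, and a local interaction cannot tell which defect is the last. We therefore act at every defect, with a strength proportional to the length of the following run along the cycle, up to a cutoff. The resulting error is small enough to be removed by iteration.

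\begin{lem}\label{lift}
Let $c$ be a counter and $h=h^*\in\Sm\cap\TT_1$. There is a locally generated $\beta$ which fixes every $\Omega_j$ and satisfies $\beta(e^{ih}ce^{-ih})=c$.
\end{lem}

\begin{proof}
Let $L\in n\ZZ$ be large. If $x\in\TT_1$ has width at most $s$, there is a unique $\hat x\in H[-s,0]$, supported on paths ending at $o$, with $\hat xe_0=\sum_{\max(a,b)=0}x_{ab}$. Put
$$\hat x_m=\alpha^m(\hat x),\qquad G_m=\frac1L\sum_{l=1}^LE^m_{[m,m+l]},\qquad g(x)=\hat xG_0\in H[-s,L].$$
Then $x=\sum_{m\in n\ZZ}\hat x_me_m$. We have $\|g(x)\|\leq|x|$, $g(x^*)=g(x)^*$ and $g(x)E_{[-s,L]}=0$. Put $G'_m=G_m-e_m$ for $m\in n\ZZ$, and $G_m'=G_m$ otherwise. For $y\in\KK[a,b]$,
\begin{equation}\label{der}
\sum_{m\in\ZZ}[\alpha^m(g(x)),y]=[x,y]+\partial_x(y),\qquad\text{where}\quad
\partial_x(y)=\sum_{m\in\ZZ}[\hat x_mG'_m,y].
\end{equation}

We estimate $\partial_x(y)$. Write $r=b-a$, and note that $\hat x_m$ commutes with $G_m'$.
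\begin{itemize}
\item The terms with $m\geq b$ vanish, since $G'_me_b=0$. So do those with $m\leq a-L$.
\item For $a<m<b$ we have $\|G'_me_b\|\leq r/L$. These terms contribute at most $2r^2|x|\|y\|/L$.
\item For $a-L<m\leq a$ the term is $\hat x_m[G_m,y]$. The projection $E^m_{[m,m+l]}$ commutes with $y$ if $m+l\leq a$, and annihilates it on both sides if $m+l\geq b$. So the term is $\hat x_mE^m_{[m,a]}y_m$, where $y_m$ commutes with $H(-\infty,a]$ and $\|y_m\|\leq2r\|y\|/L$. Fix one of the entries of $x$ which make up $\hat x$. Its contributions to $\hat x_mE^m_{[m,a]}$ for distinct $m$ have orthogonal initial supports and orthogonal final supports, because they prescribe distinct positions for the last defect before time $a$. These terms therefore contribute at most $2r|x|\|y\|/L$ in total.
\end{itemize}

The operator $\hat x_mG_m'$ annihilates $d_l$ on both sides for $l\leq m$, and commutes with $d_l$ for $l>m$. So $\partial_x$ acts entry by entry, and defines a derivation on the operators of finite width in $\TT$. If $y$ has width at most $r$, then
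\begin{equation}\label{small}
\partial_x(y)\text{ has width at most }r+s+L,\qquad|\partial_x(y)|\leq\frac{4r^2}L|x||y|.
\end{equation}
The constant does not depend on $s$. Thus $\partial_x(y)$ extends to $x\in\Sm\cap\TT_1$ and $y\in\Sm$. It commutes with $\gamma$, and $\partial_x(y)^*=-\partial_{x^*}(y^*)$.

Put $c(\tau)=e^{i\tau h}ce^{-i\tau h}$ and $c_j=\gamma^j(c(\tau))$, and define
$$T_\tau x=\sum_{j<k}\partial_x(c_j)c_j\in\Sm\cap\TT_1 .$$
The Leibniz rule shows that $[T_\tau x,c_j]=\partial_x(c_j)$ and that $T_\tau$ preserves self-adjointness. Expanding the exponentials writes $c(\tau)$ as a rapid series $\sum_rc^{(r)}(\tau)$, with continuous terms and bounds uniform in $\tau\in[0,1]$. Accordingly $T_\tau=\sum_{r,r'}T^{r,r'}_\tau$. By \eqref{small}, $T_\tau^{r,r'}$ increases widths by at most $r+r'+L$, and its norm for $|\cdot|$ is at most
$$4kL^{-1}r^2\sup_\tau|c^{(r)}(\tau)|\,\sup_\tau|c^{(r')}(\tau)| .$$
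Choose $L$ so that these bounds sum to at most $1/2$, and put $x(\tau)=\sum_{j\geq0}(-T_\tau)^jh$.

Expand $h$ in a rapid series, and expand each factor $T_\tau$ as above. Among the terms with $j$ factors, the sum of the norms weighted by the $q$th power of the width is at most $C_q(j+1)^{q+1}2^{-j}$. So $x(\tau)$ is a rapid series, uniformly in $\tau$, whose terms $x^{(r)}(\tau)\in\TT_1$ are continuous. We may take them self-adjoint. Since $x(\tau)+T_\tau x(\tau)=h$,
\begin{equation}\label{cdot}
\dot c(\tau)=i[x(\tau),c(\tau)]+i\partial_{x(\tau)}(c(\tau)).
\end{equation}

Let $\beta^\tau$ be the flow of the interaction with terms $-g(x^{(r)}(\tau))$. It fixes each $\Omega_j$, since every term annihilates the GNS vector of $\Omega_j$. We check that the integral equation \eqref{flow} holds on $\Sm$, with $\delta_\tau(y)=-i[x(\tau),y]-i\partial_{x(\tau)}(y)$.

Let $y=y_0e_b\in\KK[a,b]$, where $y_0\in H[a,b]$. Then $y$ is the strong limit of the local elements $y_l=y_0E^0_{[b,l]}$. The interaction terms supported in $[b,l]$ commute with $y_l$, so $\delta_\tau(y_l)$ is uniformly bounded. A term of a fixed range $s$ crossing the time $l$ gives a commutator with initial support under $E^0_{[b,l-s]}-e_b$, and this projection tends strongly to $0$. By \eqref{der}, $\delta_\tau(y_l)\to\delta_\tau(y)$ strongly, and dominated convergence gives \eqref{flow} for $y$. The equation passes to elements of finite width by taking bounded strong sums along the diagonals, and then to $\Sm$ by norm limits.

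It now follows from \eqref{cdot} that $\beta^\tau(c(\tau))$ is constant.
\end{proof}

\begin{prop}\label{gyr}
There is a locally generated $\beta$ such that $\vartheta=\alpha^{-1}\beta$ fixes every $\Omega_j$ and every projection $C_l=\alpha^l(C_0)$.
\end{prop}

\begin{proof}
Start with $\beta$ from Lemma \ref{move}. By \eqref{runs}, $\vartheta$ fixes $\sup_ae_a$ and $\inf_ae_a$, and hence $1_\TT$. Write $e_0=E^0_{[0,2r]}e_{2r}$ with $r\in n\ZZ$. By \eqref{runs} again, $\vartheta(e_0)$ is within $O(r^{-\infty})$ of $e_r\vartheta(E^0_{[0,2r]})e_r$, and so of $H[-r,r]e_r$. Also $\|(1-\vartheta(e_0))e_{-r}\|=O(r^{-\infty})$. The same estimates hold for $e_{-n}$. Therefore $\dist(\vartheta(d_0),\KK[-r,r])=O(r^{-\infty})$.

Write $\vartheta(d_0)=\sum_ry_r$ with $y_r\in\KK[-r,r]$ of norm $O(r^{-\infty})$. The sum $\sum_l\alpha^{nkl}(y_r)$ has width at most $2r$, and its partial sums have norm at most $4r^2\|y_r\|$. So $\vartheta(C_0)$ lies in $\Sm$ and is a counter. Lemmas \ref{homotopy} and \ref{lift} give a locally generated $\beta'$ which fixes the $\Omega_j$ and maps $\vartheta(C_0)$ to $C_0$. Replace $\beta$ by $\beta'\beta$.
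\end{proof}

We can now act by different powers of the shift on the two summands of \eqref{split}.

\begin{prop}\label{model}
For some $W\geq1$, the matrix $R=U(X^W\oplus K^{W-1})U^{-1}$ is nonnegative and admits a forgetful transducer $u:YR\to RY$.
\end{prop}

\begin{proof}
Take $\beta$ and $\vartheta$ from Proposition \ref{gyr}, and abbreviate $\beta_m=\beta_{[m,\infty)}$. The symbol $\approx$ and the word ``near'' refer to errors $O(r^{-\infty})$ in norm, uniformly in the other variables.

\emph{Step 1: the lifted vertices.} The paths which are left asymptotic to the cycle define a central projection of $H^{**}$. It is fixed by $\alpha$ and by the $\beta_m$, and also by $\beta$, in view of \eqref{runs}. We work under its complement, where every path lifts uniquely to $Y$. Let $v_m(i)$ be the projection saying that the lift is at the vertex $i$ at time $m$. It is fixed by $\beta_l$ for $l\geq m$.

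Let $\PP[a,b]$ be the finite-dimensional algebra generated by $H[a,b]$ and the $v_a(i)$. It acts faithfully on the paths of $Y$ of length $b-a$, and contains $v_m(i)$ for $a\leq m\leq b$. The relative commutant in it of the $v_b(i)$ is $\End(Y^{b-a})$. We have
\begin{equation}\label{rec}
v_b(i)(1-E_{[a,b]})\in H[a,b],\qquad v_b(i)E_{[a,b]}=v_m(i-b+m)E_{[a,b]}\quad(a\leq m\leq b).
\end{equation}
Here and below, terms such as the last one are zero when $i$ is off the cycle.

For $i\in\ZZ/nk$ we have $v_m(i)E^j_{[m,\infty)}=C_{m-i}E^j_{[m,\infty)}$. Apply $\vartheta^{\pm1}$ and use \eqref{runs} to get
$$\big(\vartheta^{\pm1}(v_m(i))-v_m(i)\big)E^j_{[m-r,\infty)}\approx0 .$$
The first factor is near the weak closure of $H(-\infty,m+r]$. Every state of that algebra supported on $E^j_{[m-r,m+r]}$ can be continued to the right along the cycle. We may therefore replace $E^j_{[m-r,\infty)}$ by $E^j_{[m-r,m+r]}$. Together with \eqref{runs} and \eqref{rec}, this gives, for $a+2r\leq m\leq b-2r$,
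\begin{equation}\label{vert}
\beta^{\pm1}(v_b(i))\approx\beta^{\pm1}\big(v_b(i)(1-E_{[a,b]})\big)+v_{m\pm1}(i-b+m)\,\beta^{\pm1}(E_{[a,b]}).
\end{equation}

\emph{Step 2: construction of $R$ and $u$.} Put $W=10r$ and $\kappa=\beta_0\beta^{-1}$. By \eqref{LR}, $\kappa(x)\approx x$ for contractions $x\in H[r,\infty)$. Use \eqref{vert} for $\beta^{-1}$ with $(a,m,b)=(2r,4r,W)$, expand $v_{4r-1}$ by \eqref{rec} on $[0,4r-1]$, and apply $\beta_0$. The result is
\begin{equation}\label{kappa}
\kappa(v_W(i))\approx F_i+v_0(i-W+1)Q,\qquad Q\approx\beta_0(E_{[0,4r-1]})E_{[2r,W]},
\end{equation}
with $F_i,Q\in H[0,W]$. For large $r$ there is thus a partition of unity by projections $P(i)\in\PP[0,W]$ with $P(i)\approx\kappa(v_W(i))$. For a vertex $v$ of $X$, the sum $\sum_{\pi(i)=v}P(i)$ is near the central projection of $\PP[0,W]$ which prescribes $v$ at time $W$. Hence the two are equal.

Define the entry $R(i',i)$ to be the range of $P(i)$ on the paths of length $W$ starting at $i'$. Row $i'$ of $Y^aRY^b$ is then the space of paths in $X$ of length $a+W+b$ starting at $\pi(i')$. On $YR$ the columns are given by the projections $\alpha(P(i))$. On $RY$ they are given by
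$$P^+(i)=\sum_{e:\,i'\to i}P(i')\,\chi_{\pi(e)},$$
where $e$ runs over the edges of $Y$ ending at $i$, and $\chi_{\pi(e)}\in H[W,W+1]$ is the projection onto the edge $\pi(e)$. By \eqref{stair},
$$w\,\alpha(P(i))\,w^*\approx w\,\alpha\kappa(v_W(i))\,w^*=\kappa(v_{W+1}(i))\approx P^+(i).$$
So there is a unitary $u\in\PP[0,W+1]$ with $u\approx w$ and $u\,\alpha(P(i))\,u^*=P^+(i)$ for all $i$. This is a transducer $YR\to RY$.

\emph{Step 3: forgetfulness.} Put $N=3W$. Then $u_N=u\,\alpha(u)\cdots\alpha^{N-1}(u)$, so $\Ad u_N\approx\beta_0\beta_N^{-1}$. By \eqref{vert} with $(a,m,b)=(2W,2W+2r,N)$, the projection $\beta(v_N(i))$ is near $\PP[W,N+r]$. Applying $\kappa$ gives
\begin{equation}\label{far}
\beta_0(v_N(i))\approx\sum_{i'}P(i')a_{ii'},\qquad a_{ii'}\in H[W,N+r].
\end{equation}
In estimating $\eta_N$ and $\eta_N'$ it suffices to take $D=Y^j$, with bounds uniform in $j$. Indeed, any row or column of a given $D$ is dominated by one of $Y^j$ for large $j$, and we may compress.

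A contraction $y\in\End(Y^jR)$ is an element of $\PP[-j,W]$ which commutes with the $P(i)$. By \eqref{LR}, $u_N^*yu_N\approx\beta_0^{-1}(y)$, and this is near $\PP[-j,N]$. Since $y$ commutes with the right side of \eqref{far}, $\beta_0^{-1}(y)$ nearly commutes with the $v_N(i)$. Cutting by these projections shows that it is near $\End(Y^{j+N})$.

A contraction $x\in\End(RY^j)$, placed on $[N,N+W+j]$, is a sum $\sum_iv_N(i)x_i$ with contractions $x_i\in H[N,N+W+j]$. By \eqref{LR},
$$u_Nxu_N^*\approx\sum_i\beta_0(v_N(i))\;\beta_W\beta_N^{-1}(x_i).$$
By \eqref{stair}, $\beta_W\beta_N^{-1}$ is implemented by a unitary near $H[W,N+W]$. With \eqref{far}, this puts $u_Nxu_N^*$ near the algebra generated by the $P(i)$ and $H[W,N+W+j]$. That algebra contains the column projections of $RY^{N+j}$, and their relative commutant in it is $\End(Y^{N+j})$. Since $u_Nxu_N^*$ commutes with the column projections, it is near $\End(Y^{N+j})$.

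Thus $\eta_N$ and $\eta_N'$ are $O(r^{-\infty})$, and $u$ is forgetful for large $r$.

\emph{Step 4: identification of $R$.} The matrix $R$ commutes with $Y$. By Step 2 it induces $X^W$ on the quotient by $\mathcal Z$. It remains to find its restriction to $\mathcal Z$.

Let $i'\neq i''$ be vertices of the cycle with the same image $v$ in $X$. Let $P(i)_{i'}$ and $P(i)_{i''}$ be the corresponding components of $P(i)$, both acting on the paths of $X$ starting at $v$. By \eqref{kappa} they are near each other, and so have equal rank, unless $i$ is $i'+W-1$ or $i''+W-1$. For $i=i'+W-1$ their difference is near a product $ef$ of two projections. The difference is self-adjoint, so it is also near $efe\geq0$. Hence the rank of $P(i)_{i'}$ is at least that of $P(i)_{i''}$. Rows $i'$ and $i''$ of $R$ have the same sum, and it follows that
$$(\mathbf e_{i'}-\mathbf e_{i''})R=m\,(\mathbf e_{i'}-\mathbf e_{i''})K^{W-1}$$
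for an integer $m=m(i',i'')\geq0$. By Lemma \ref{trans}, $R$ is invertible on the dimension group of $Y$, and hence on its direct summand $\mathcal Z$. So the integer eigenvalue $m$ of $RK^{1-W}$ equals $1$, and $R|_{\mathcal Z}=K^{W-1}$.
\end{proof}

We now recall the sign-gyration numbers of Boyle and Krieger \cite{BK}, in the relative form of \cite{KRW} and \cite{KR2}; see also \cite{Wa}. Order the vertices and edges of each graph. Lexicographic order then gives an ordered list of representatives of the orbits of each length. A \emph{matching} is an equivariant bijection between the periodic points of two shifts. Suppose that in length $m$ it sends the $i$th representative to $\sigma^{k_i}$ of the $s_m(i)$th representative. Its sign-gyration numbers are
$$SG_m=\sum_ik_i+\frac m2\,\#\{j\geq1:2^j\mid m\text{ and }s_{m/2^j}\text{ is odd}\}\in\ZZ/m,\qquad m\geq2 .$$
They are additive under composition.

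An \emph{elementary equivalence} from $RS$ to $SR$ is a pair $(R,S)$ of integer matrices. It induces the isomorphism $R$ of dimension modules. We use the following three results. The first two are in the papers just cited, and the third follows from the main theorem of \cite{Dec}.
\begin{enumerate}
\item[(S1)] There are numbers $\sgc_m(R,S)\in\ZZ/m$ which, for fixed $m$ and fixed matrix sizes, depend only on the entries modulo a suitable positive integer. For nonnegative $R,S$ they are the numbers $SG_m$ of Williams' elementary conjugacy. For $(R,I)$ this conjugacy is the shift.
\item[(S2)] Every isomorphism $\varphi$ of dimension modules is induced by a path of elementary equivalences. The signed sum $\sgc_m(\varphi)$ along the path depends only on $\varphi$. If $\varphi$ is induced by a conjugacy, then $\sgc_m(\varphi)$ is the number $SG_m$ of that conjugacy.
\item[(S3)] Let $\varphi$ be an isomorphism between the dimension triples of primitive matrices $A$ and $B$. If some matching has $SG_m=\sgc_m(\varphi)$ for all $m\geq2$, then $\varphi$ is induced by a conjugacy $\Sigma_A\to\Sigma_B$.
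\end{enumerate}

From (S1) we obtain an additivity rule. Split the index sets of $(R,S)$ into a first and a second block. Suppose that no closed walk of length at most $2m$ in the bipartite graph of nonzero entries meets both blocks. Then $\sgc_m(R,S)$ is the sum of the values on the two diagonal blocks. For nonnegative matrices this holds because the lists of orbits of length at most $m$ are concatenated. In general, replace each negative entry by a congruent positive one.

Given $A$, fix $N_0\geq2$ such that $\Sigma_A$ has orbits of every length greater than $N_0$. For $B$ shift equivalent to $A$, the vectors $(SG_m)_{2\leq m\leq N_0}$ of all matchings from $\Sigma_A$ to $\Sigma_B$ form a subgroup $\Lambda$ of $\bigoplus_{m=2}^{N_0}\ZZ/m$. It depends only on the numbers of orbits, and so only on the shift equivalence class. Put
$$\ob(\varphi)=(\sgc_m(\varphi))_{2\leq m\leq N_0}+\Lambda .$$
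This is additive under composition, and it vanishes on isomorphisms induced by conjugacies. Let $\varepsilon_n$ be the class of the generator $1$ of $\ZZ/n$.

\begin{prop}\label{implant}
Let $2\leq n\leq N_0$. There are a primitive matrix $B$ and an isomorphism $\varphi$ from the dimension triple of $A$ to that of $B$ such that $\ob(\varphi)=\varepsilon_n$, and such that $(H_A,\alpha_A)$ and $(H_B,\alpha_B)$ are conjugate by an exponentially local isomorphism.
\end{prop}

\begin{proof}
Choose $k\geq2$ with $nk>N_0$, and let $M>N_0+1$ be a large multiple of $nk$. Fix $1<\lambda<r(A)$. Evaluate $\det(1-tY)=\Phi(t)(1-t^n-f(t))$ at $t=1/\lambda$. For large $M$ this shows that $r(Y)<\lambda$ and that $\sum_m\operatorname{tr}(Y^m)\lambda^{-m}/m$ is bounded independently of $M$. The only orbit of $\Sigma_Y$ of length less than $M-1$ has length $nk$. So for large $M$, the shift $\Sigma_Y$ has no more orbits of any length than $\Sigma_A$.

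By Krieger's embedding theorem and Nasu's masking lemma \cite[Sections 10.1 and 10.2]{LM}, we may assume after a conjugacy that $Y$ is an induced subgraph of the graph of $A$. Let $R$ and $u$ be as in Proposition \ref{model}. For large $\ell>N_0$, the matrix
$$S=U(X^{\ell-W}\oplus K^{\ell-W+1})U^{-1}$$
is positive, since it differs from $Y^{\ell-W}$ by a bounded matrix. It satisfies $RS=Y^\ell$.

We recode once more. To each outside vertex which receives an edge from $Y$, attach a new incoming chain of $\ell$ edges. Replace each word consisting of $\ell$ edges of $Y$ and an exit edge by a new edge to the start of the appropriate chain, followed by that chain. Replace each excursion into $Y$ that uses fewer than $\ell$ edges of $Y$ by a new simple path of the same length outside $Y$. Delete the old exit edges. This is a conjugacy, after which $A$ has the first of the two forms
$$A=\begin{pmatrix}A_0&a\\RSb&Y\end{pmatrix},\qquad B=\begin{pmatrix}A_0&aR\\Sb&Y\end{pmatrix}.$$
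The nonzero columns of $b$ belong to the starts of the chains. The second formula defines $B$. Its graph is irreducible and contains $Y$, so $B$ is primitive.

For $\hat R=I\oplus R$ we have
$$A\hat R=\begin{pmatrix}A_0&aR\\RSb&YR\end{pmatrix},\qquad\hat RB=\begin{pmatrix}A_0&aR\\RSb&RY\end{pmatrix}.$$
Let $\hat u$ be $u$ on the lower right block and the identity on the others. Decompose the path spaces according to the set of times at which the vertex lies in $Y$. This decomposition is preserved by $\hat u_N$ and by the operators in the definition of $\eta_N$ and $\eta_N'$. Suppose that the vertex at some time $t\in[0,N]$ lies outside $Y$. There $\hat R$ is the identity, so $\hat u_t^*y\hat u_t$ belongs to $\End(DA^t)$ and commutes with the remaining steps. On the one remaining summand, $\hat u_N=u_N$. Hence $\eta_N(\hat u)\leq\eta_N(u)$, and likewise for $\eta_N'$. Lemma \ref{trans} gives the required conjugacy, and an isomorphism $\varphi$ induced by $\hat R$.

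It remains to compute $\ob(\varphi)$. Consider the path $(R_i,S_i)_{1\leq i\leq q}$ from $Y$ to $Y$ made of $W-1$ copies of $(Y,I)$, followed by
$$(U,\,U^{-1}Y),\qquad(X\oplus I,\,I\oplus K),\qquad(U^{-1},\,YU).$$
Then $R=R_1\cdots R_q$. Let $2\leq m\leq N_0$. The pairs $(Y,I)$ contribute $0$ to $\sgc_m$, since $\Sigma_Y$ has no orbit of length at most $N_0$. The two pairs involving $U$ cancel by (S2), and $\sgc_m(I,K)=0$. By additivity the total is $\sgc_m(X,I)$. The cycle is the only orbit of $\Sigma_X$ of length at most $N_0$, so this is $1$ if $m=n$ and $0$ otherwise.

Finally, the pairs
$$\hat R_i=\begin{pmatrix}I&0\\0&R_i\end{pmatrix},\qquad
\hat S_i=\begin{pmatrix}A_0&aR_1\cdots R_{i-1}\\R_{i+1}\cdots R_qSb&S_i\end{pmatrix}$$
form a path from $A$ to $B$ which induces $\hat R$. A closed walk meeting both blocks must traverse one of the chains, so its length exceeds $2N_0$. Additivity gives $\sgc_m(\hat R_i,\hat S_i)=\sgc_m(R_i,S_i)$ for $m\leq N_0$. Hence $\ob(\varphi)=\varepsilon_n$. The preliminary conjugacies do not change $\ob$, and they induce strictly local isomorphisms of the homoclinic algebras.
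\end{proof}

\begin{proof}[Proof of the Theorem]
Suppose first that $A$ and $B$ are primitive. Necessity is Proposition \ref{nec}. Conversely, a shift equivalence gives an isomorphism $\varphi$ of dimension triples. The class $\ob(\varphi)$ is a finite sum of classes $\varepsilon_n$. Applying Proposition \ref{implant} repeatedly, we find a primitive matrix $A'$, an exponentially local conjugacy from $(H_A,\alpha_A)$ to $(H_{A'},\alpha_{A'})$, and an isomorphism $\chi$ between the dimension triples of $A$ and $A'$ with $\ob(\chi)=\ob(\varphi)$.

Since $\ob(\varphi\chi^{-1})=0$, some matching has $SG_m=\sgc_m(\varphi\chi^{-1})$ for $m\leq N_0$. For $m>N_0$, rotating one orbit of length $m$ changes $SG_m$ arbitrarily and leaves the other numbers fixed. So we can obtain equality for all $m$. By (S3), $\Sigma_{A'}$ and $\Sigma_B$ are conjugate. This gives a strictly local conjugacy from $(H_{A'},\alpha_{A'})$ to $(H_B,\alpha_B)$, and the composite is the required $\Theta$.

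Now let $A$ be irreducible of period $d$, and let $A_*$ be a primitive component of $A^d$. Then $H_A$ has $d$ simple summands. They are permuted cyclically by $\alpha_A$, and the return system on each is conjugate to $(H_{A_*},\alpha_{A_*})$. Likewise, the dimension group of $A$ has $d$ simple summands which are permuted cyclically, with return triple that of $A_*$. Both conjugacy and shift equivalence therefore amount to equality of the periods together with the same relation between the primitive components. The primitive case completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BD} B. Bilich and A. Dor-On, \emph{Graded classification of Leavitt path algebras in terms of strong shift equivalence}, arXiv:2609.11834.

\bibitem{BG} F. P. Boca and P. Goldstein, \emph{Topological entropy for the canonical endomorphism of Cuntz--Krieger algebras}, Bull. London Math. Soc. \textbf{32} (2000).

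\bibitem{Bo} M. Boyle, \emph{Lower entropy factors of sofic systems}, Ergodic Theory Dynam. Systems \textbf{3} (1983).

\bibitem{BK} M. Boyle and W. Krieger, \emph{Periodic points and automorphisms of the shift}, Trans. Amer. Math. Soc. \textbf{302} (1987).

\bibitem{BrK} O. Bratteli and A. Kishimoto, \emph{Trace scaling automorphisms of certain stable AF algebras II}, Q. J. Math. \textbf{51} (2000).

\bibitem{Br} N. P. Brown, \emph{Topological entropy in exact $C^*$-algebras}, Math. Ann. \textbf{314} (1999).

\bibitem{Cho} M. Choda, \emph{Entropy of Cuntz's canonical endomorphism}, Pacific J. Math. \textbf{190} (1999).

\bibitem{Dec} \emph{Conjugacy for mixing subshifts of finite type is decidable}, preprint, arXiv:2612.45226.

\bibitem{Cu} J. Cuntz, \emph{K-theory for certain $C^*$-algebras}, Ann. of Math. \textbf{113} (1981).

\bibitem{CK} J. Cuntz and W. Krieger, \emph{A class of $C^*$-algebras and topological Markov chains}, Invent. Math. \textbf{56} (1980).

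\bibitem{EK} D. E. Evans and A. Kishimoto, \emph{Trace scaling automorphisms of certain stable AF algebras}, Hokkaido Math. J. \textbf{26} (1997).

\bibitem{HW} M. B. Hastings and X.-G. Wen, \emph{Quasiadiabatic continuation of quantum states: the stability of topological ground-state degeneracy and emergent gauge invariance}, Phys. Rev. B \textbf{72} (2005).

\bibitem{Ho} C. G. Holton, \emph{The Rohlin property for shifts of finite type}, J. Funct. Anal. \textbf{229} (2005); arXiv:math/0411394.

\bibitem{KP} D. B. Killough and I. F. Putnam, \emph{Ring and module structures on dimension groups associated with a shift of finite type}, Ergodic Theory Dynam. Systems \textbf{32} (2012).

\bibitem{KR1} K. H. Kim and F. W. Roush, \emph{Decidability of shift equivalence}, in Dynamical Systems, Lecture Notes in Math. 1342, Springer, 1988.

\bibitem{KR2} K. H. Kim and F. W. Roush, \emph{The Williams conjecture is false for irreducible subshifts}, Ann. of Math. \textbf{149} (1999).

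\bibitem{KRW} K. H. Kim, F. W. Roush and J. B. Wagoner, \emph{Automorphisms of the dimension group and gyration numbers}, J. Amer. Math. Soc. \textbf{5} (1992).

\bibitem{KW} D. Kretschmann and R. F. Werner, \emph{Quantum channels with memory}, Phys. Rev. A \textbf{72} (2005).

\bibitem{Kr} W. Krieger, \emph{On dimension functions and topological Markov chains}, Invent. Math. \textbf{56} (1980).

\bibitem{LM} D. Lind and B. Marcus, \emph{An Introduction to Symbolic Dynamics and Coding}, Cambridge University Press, 1995.

\bibitem{NSY} B. Nachtergaele, R. Sims and A. Young, \emph{Quasi-locality bounds for quantum lattice systems. I}, J. Math. Phys. \textbf{60} (2019).

\bibitem{Ru} D. Ruelle, \emph{Noncommutative algebras for hyperbolic diffeomorphisms}, Invent. Math. \textbf{93} (1988).

\bibitem{Vo} D. Voiculescu, \emph{Dynamical approximation entropies and topological entropy in operator algebras}, Comm. Math. Phys. \textbf{170} (1995).

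\bibitem{Wa} J. B. Wagoner, \emph{Strong shift equivalence theory and the shift equivalence problem}, Bull. Amer. Math. Soc. \textbf{36} (1999).

\bibitem{Wi} R. F. Williams, \emph{Classification of subshifts of finite type}, Ann. of Math. \textbf{98} (1973); errata, \textbf{99} (1974).

\end{thebibliography}

\end{document}
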